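\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand\E{\mathbb{E}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\HH{\mathcal{H}}
\newcommand\UU{\mathcal{U}}
\newcommand\VV{\mathcal{V}}
\newcommand\FF{\mathcal{F}}
\newcommand\DD{\mathcal{D}}
\newcommand\ZZ{\mathcal{Z}}
\newcommand\bn{\mathbf{n}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Main Theorem}
\newtheorem*{Th}{Theorem}
\numberwithin{equation}{section}

\begin{document}
\title{Near-Prime Tuples without Siegel Zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
All known bounds for the length of an interval that contains $m$ primes infinitely often are exponential in $m$. This remains so under the Elliott-Halberstam conjecture, and under Wright's assumption of Siegel zeros, which gives $e^{1.9828m}$. We prove unconditionally that a quasi-polynomial length suffices if each prime may carry a polylogarithmic multiplier. Any set of $\gg m^{\log_2 m+5}$ integers contains $h_1,\dots,h_m$ such that, for infinitely many $n$, every $n+h_i$ is a prime times an integer of size $(\log n)^{O(1)}$. We do not improve the bound for the primes themselves.
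\end{abstract}
\maketitle

\section{Introduction}

Write $p_n$ for the $n$th prime and
$$H_m=\liminf_{n\to\infty}(p_{n+m}-p_n).$$
The prime tuples conjecture predicts that $H_m$ has order $m\log m$. Zhang \cite{Zh} showed that $H_1$ is finite, and Maynard \cite{Ma} and Tao did the same for every $H_m$. The successive bounds of Maynard, Polymath 8b \cite{Po}, Baker and Irving \cite{BI}, and Stadlmann \cite{St1} are
\begin{gather*}
H_m\ll m^3e^{4m},\\
H_m\ll me^{(4-28/157)m},\\
H_m\ll e^{3.815m},\\
H_m\ll e^{3.8075m}.
\end{gather*}
The Elliott-Halberstam conjecture would give $H_m\ll me^{2m}$ \cite{Po}. The records for small $m$ have fallen repeatedly in 2026 (see \cite{St2} and \cite{Le}), but the dependence on $m$ is still exponential.

These bounds have a common source. With level of distribution $\theta$, the Maynard-Tao sieve finds about $\theta M_k/2$ primes among $k$ shifts, where $M_k$ is the solution of a variational problem. It is shown in \cite{Po} that $M_k\leq \frac{k}{k-1}\log k$. Raising $\theta$ therefore changes only the constant in the exponent.

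\section{Introduction: Siegel Zeros}

A Siegel zero is a real zero $\beta$ of $L(s,\chi)$, for a real primitive character $\chi$ mod $q$, with $(1-\beta)\log q$ small. Heath-Brown \cite{HB1} proved that a sequence of such zeros would force infinitely many twin primes. Wright \cite{Wr} asked what they would say about longer tuples, and obtained the following.

\begin{Th}[Wright 2021]
There is a constant $R$ such that, if infinitely many real primitive characters have a zero $\beta>1-(\log q)^{-R}$, then $H_m\ll e^{1.9828m}$.
\end{Th}

The zero doubles the density of primes in half of the residue classes, and this doubles the output of the sieve. Wright observed that an optimal level of distribution on top of this would give $e^{(1+\varepsilon)m}$, which is again exponential.

The hypothesis of these theorems has recently been refuted \cite{OA}. See also the accounts of Banks \cite{Ba} and Kerr \cite{Ke}.

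\begin{Th}[OpenAI 2026]
There is a constant $c>0$ such that $(1-\beta)\log q\geq c$ for every real zero $\beta$ of the $L$-function of a real primitive character of conductor $q\geq 3$.
\end{Th}

The question behind Wright's paper remains: how much more can be put into a bounded interval than the Maynard-Tao sieve allows? We show that for a set of integers slightly larger than the primes, the exponential can be removed altogether.

\section{Main Result}

Call an integer $n\geq 3$ a \emph{$C$-near prime} if $n=ap$ with $p$ prime and $a\leq(\log n)^C$. The number of these up to $x$ is asymptotic to $Cx\log\log x/\log x$. Let $H_m^*$ be the least $H$ such that, for some $C$, infinitely many disjoint intervals of length $H$ contain $m+1$ integers that are $C$-near primes.

Clearly $H_m^*\leq H_m$, and we know of no earlier subexponential bound for $H_m^*$. Below, $\log_2$ is the logarithm to base 2.

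\begin{mainthm}\label{main1}
For $m\geq 1$,
$$H_m^*\ll m^{\log_2 m+5}.$$
\end{mainthm}

As in the theorem of Maynard and Tao, the shifts may be prescribed.

\begin{mainthm}\label{main2}
There is an absolute constant $c$ with the following property. Let $m\geq 2$, and let $\HH$ be a finite set of at least $cm^{\log_2m+5}$ integers. Then there are distinct $h_1,\dots,h_m\in\HH$ and a constant $C$ such that
$$n+h_1,\ \dots,\ n+h_m$$
are all $C$-near primes for infinitely many $n$.
\end{mainthm}

Thus $k$ shifts yield $\exp(c'\sqrt{\log k})$ near primes, for some $c'>0$, where the sieve yields a constant times $\log k$ primes. Both theorems are unconditional, and neither uses \cite{OA}.

\section{Methods}

We start from the identity $N+a=a(1+N/a)$ for $a\mid N$, which Heath-Brown \cite{HB2} and Hildebrand \cite{Hi} used to study consecutive integers. When $N$ is very divisible, a single prime $1+N/a$ occurs, with different multipliers $a$, in more short blocks of integers than any prescribed power of $\log N$. Averaging over these blocks compensates for the sparseness of the primes and lets us replace them by a bounded model.

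This step is a transference principle in the sense of Green and Tao \cite{GT1}. Its closest relatives are the densification argument of Conlon, Fox and Zhao \cite{CFZ} and the narrow progressions of Tao and Ziegler \cite{TZ}, who also average over polylogarithmically many differences.

A nonnegative model with mean at least 1 and supremum $A$ gives $m$ near primes among $mA$ shifts. If bounding the model requires $J$-point correlations of a sieve weight, then $A$ is about $J$. The cubes that define the Gowers norms would make $J$ exponential in $m$. The key point is that $J=m^{\log_2m+O(1)}$ is enough (Theorem \ref{vino}).

We write $\E$ for an average or expectation and $[N]=\{1,\dots,N\}$. Besides Szemer\'edi's theorem \cite{Sz} and classical prime number theory, we use three results.

\begin{theorem}[Host-Kra; Frantzikinakis-Host-Kra]\label{HK}
Let $(X,\mu,T)$ be an invertible measure-preserving system, and let $s\geq1$. All functions below are real and bounded.

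(a) Given $F_v$ for $v\in\{0,1\}^{s+1}\setminus\{0\}$, the averages of $\prod_v T^{v\cdot\bn}F_v$ over $\bn$ in any boxes of $\Z^{s+1}$ whose sides tend to infinity converge in $L^2$. The limit $\DD(F_v)$ does not depend on the boxes.

(b) Let $m\leq s$, and let $h_1,\dots,h_m$ be distinct integers. Suppose that $\int F_a\,\DD(F_a,\dots,F_a)=0$ for some $a\leq m$. Then the average of
$$\int T^{dh_1}F_1\cdots T^{dh_m}F_m\,d\mu$$
over integers $d\leq D$, or over primes $d\leq D$, tends to $0$ as $D\to\infty$.
\end{theorem}

The limits $\DD(F_v)$ are called \emph{dual functions}. Part (a) is Theorem 1.2 of \cite{HK}. For integers $d$, part (b) is the usual bound for linear averages by a Host-Kra seminorm. The comparison of primes with reduced residue classes in \cite[Section 3]{FHK} reduces the case of primes to that of integers.

A \emph{filtered nilmanifold of degree $s$} is a quotient $G/\Lambda$ of a connected, simply connected nilpotent Lie group by a lattice, together with connected rational subgroups
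$$G=G_0=G_1\supseteq\dots\supseteq G_{s+1}=\{1\},\qquad [G_a,G_b]\subseteq G_{a+b}.$$
A \emph{polynomial sequence} is a map $g(n)=g_0g_1^n\cdots g_s^{\binom ns}$ with $g_a\in G_a$. These sequences form a group, in which the $\Lambda$-valued ones are cocompact. They are preserved by substitutions $n\mapsto a+dn$, and their $(s+1)$-fold differences are trivial. See \cite{GT3} and \cite{GTZ}.

\begin{theorem}[Green-Tao-Ziegler \cite{GTZ}]\label{inverse}
Given $s\geq1$ and $\delta>0$, there are $\delta'>0$ and a finite list of filtered nilmanifolds of degree $s$ with the following property. If $F:[N]\to[-1,1]$ has Gowers norm $\|F\|_{U^{s+1}[N]}\geq\delta$, then
$$|\E_{n\leq N}F(n)\Psi(g(n)\Lambda)|\geq\delta'$$
for some $G/\Lambda$ on the list, some polynomial sequence $g$, and some $\Psi$ of Lipschitz norm at most $1/\delta'$.
\end{theorem}

\begin{theorem}[Bourgain-Demeter-Guth \cite{BDG}]\label{VMVT}
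For $s\geq1$ and $\varepsilon>0$,
$$\int_{[0,1]^s}\Big|\sum_{0\leq n<M}e(\alpha_1n+\dots+\alpha_sn^s)\Big|^{s(s+1)}d\alpha\ll_{s,\varepsilon} M^{s(s+1)/2+\varepsilon}.$$
\end{theorem}

\section{Remarks}

We would have liked to prove Main Theorem \ref{main1} for $H_m$, and we have not. The multipliers are essential to the method. A prime lies in boundedly many intervals of bounded length, so without them there is nothing to average over. The exponent $C$ depends on $\HH$, and our argument, which uses compactness, does not compute it.

If multipliers up to $n^\varepsilon$ were allowed, with $\varepsilon$ fixed, the set would have positive density, and $O(m/\varepsilon)$ shifts would suffice by pigeonhole. In our theorems the tuple stays fixed while the density tends to zero. For recent work on consecutive integers with large prime factors in the positive density range, see \cite{Ya}.

The exponent $\log_2m$ appears because a nilpotent group of class $m$ can have derived length about $\log_2 m$. If Theorem \ref{vino} holds with $J(s)$ polynomial in $s$, then our proof gives a polynomial bound for $H_m^*$.

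\section{Outline}

The proof has four parts.

1.) In Sections \ref{shift} and \ref{sieve} we construct linear forms indexed by a finite abelian group, and sieve majorants for their prime values. Each form belongs to many blocks of consecutive integers.

2.) In Sections \ref{CS} and \ref{models} we use the commutativity of the group to replace the primes by a bounded function on a measure-preserving system.

3.) In Section \ref{dilation} we show that this function counts patterns $N+ph_1,\dots,N+ph_m$ with $p\mid N$, on average over primes $p$. Dividing by $p$ gives the tuple we want. This step uses Tao's entropy decrement argument \cite{Ta}, in the form developed in \cite{FH} and \cite{TT}.

4.) In Section \ref{vin} we prove the estimate that bounds the function, and in Section \ref{end} we finish the proof.

From now on $m$ and $\HH$ are as in Main Theorem \ref{main2}, and we translate $\HH$ so that its elements are positive. We assume that the conclusion fails. Then for every $C$ there is an $n_0(C)$ such that
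\begin{equation}\label{fail}
n+\HH\text{ contains fewer than $m$ $C$-near primes whenever }n>n_0(C).
\end{equation}

\section{Shifting by Smooth Numbers}\label{shift}

Fix an integer $w\geq2$ and put $B=w!$. Let $y$ be an integer that is large in terms of $w$, and put $x=\lfloor\exp(y^5)\rfloor$.

By Page's theorem \cite[Chapter 20]{Da}, there is a prime $p_0$, tending to infinity with $y$, such that
\begin{equation}\label{PNT}
\pi(z;q,a)=\frac{\operatorname{li}(z)}{\varphi(q)}+O\big(z\exp(-c_1y^{5/2})\big)
\end{equation}
whenever $\sqrt x\leq z\leq x^2$, $q\leq\exp(y^{5/2})$, $p_0\nmid q$ and $(a,q)=1$. Indeed, we may take the largest prime factor of the exceptional conductor, or any large prime if there is no such conductor.

\begin{lemma}\label{seeds}
There is a multiple $Y$ of $B$, depending only on $w$, such that the following holds for arbitrarily large $y$. There is a set $\UU$ of at least $y^{w-1}$ integers $u$ for which the numbers $u+jY$, $0\leq j<B$, lie in $[y^w]$ and have all their prime factors in
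$$\mathcal P=\{\ell\leq y:\ \ell\text{ prime},\ \ell\nmid p_0Y\}.$$
\end{lemma}

\begin{proof}
By Dickman's theorem, the $y$-smooth integers coprime to $Bp_0$ have density $\gg_w1$ in $[y^w]$. Cut $[y^w]$ into progressions of difference $B$ and large bounded length. By Szemer\'edi's theorem, $\gg_wy^w$ of them contain a $B$-term progression of such integers, with difference $Bd$ for some $d\ll_w1$.

The greatest common divisor $d'$ of the terms of such a progression is coprime to $B$, so it divides $d$. Dividing by $d'$ gives a progression whose terms are coprime to its difference $Y=Bd/d'$. Now apply the pigeonhole principle to $(d,d')$, first for each $y$ and then as $y$ varies.
\end{proof}

Put $Q=y\varphi(Y^2)$ and $\Gamma=(\Z/Q\Z)^{\mathcal P}$. For $e\in\Gamma$, with coordinates $0\leq e_\ell<Q$, let
$$M_e=\prod_{\substack{\ell\leq y^2\\ \ell\nmid p_0Y}}\ell\cdot\prod_{\ell\in\mathcal P}\ell^{e_\ell},$$
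where $\ell$ runs over primes. Then $\log M_e\ll_wy^2$. Choose $0\leq c_e<Y$ with $M_ec_e\equiv-1\pmod Y$, and define
$$L_e(t)=\frac{1+M_e(Yt+c_e)}{Y}=M_et+b_e.$$
Here $1\leq b_e\leq M_e$ and $(b_e,M_e)=1$. The $M_e$ are distinct, so no two of these forms are proportional.

Let $\Omega$ be the set of pairs $\omega=(e,t)$ with $e\in\Gamma$ and $t$ an integer in $(x,2x]$. The group $\Gamma$ acts on $\Omega$ by translating $e$. We write $L(\omega)=L_e(t)$, so that $x\leq L(\omega)\leq x^2$. For $u\in\UU$ and $0\leq j<B$, define
$$\gamma_j(u)=\big(-\operatorname{ord}_\ell(u+jY)\big)_{\ell\in\mathcal P}\in\Gamma.$$
Subscripts of $\gamma$ are read modulo $B$.

\begin{lemma}\label{lines}
(a) For $j\not\equiv j'\pmod B$, the map $u\mapsto\gamma_j(u)-\gamma_{j'}(u)$ is injective and never zero.

(b) For each $\omega=(e,t)$ and $u$ there is an integer $N=N(\omega,u)$ such that
$$(u+jY)\,L(\omega+\gamma_j(u))\equiv N+j\pmod Y\qquad(0\leq j<B).$$

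(c) For each $u$, and all but a proportion $O_w(\log y/y)$ of $e\in\Gamma$, these congruences are equalities for all $j$ and $t$.
\end{lemma}

\begin{proof}
Each $u+jY$ has $O_w(\log y)$ prime factors, counted with multiplicity, which is much less than $Q$. So $\gamma_j(u)-\gamma_{j'}(u)$ determines the ratio $(u+j'Y)/(u+jY)$. This ratio is not 1 and determines $u$, which proves (a).

Put $a=u+jY$ and $e'=e+\gamma_j(u)$. Since $\ell^Q\equiv1\pmod{Y^2}$ for $\ell\in\mathcal P$, we have
\begin{equation}\label{wrap}
aM_{e'}\equiv M_e\pmod{Y^2}.
\end{equation}
Hence $M_ec_{e'}\equiv-u\pmod Y$. So $c_{e'}$ does not depend on $j$, and $N=(u+M_e(Yt+c_{e'}))/Y$ is an integer. Moreover
$$YaL_{e'}(t)=a+aM_{e'}(Yt+c_{e'})\equiv Y(N+j)\pmod{Y^2},$$
which is (b). Equality holds in (\ref{wrap}) unless $e_\ell<\operatorname{ord}_\ell(a)$ for some $\ell$, and (c) follows.
\end{proof}

\section{The Sieve}\label{sieve}

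Define $f(\omega)=\log x/\log y$ if $L(\omega)$ is a prime times an integer $b\leq y$, and $f(\omega)=0$ otherwise.

We need a nested family of majorants for $f$, and the Brun-Hooley sieve \cite{FoH} provides one. For $l\geq1$, let $\mathcal R_l$ be the set of primes $p>y^2$ with $x^{2^{-l-1}}<p\leq x^{2^{-l}}$. Then $\sum_{p\in\mathcal R_l}1/p\leq1$, and only $O(\log y)$ of these sets are nonempty. Let $\kappa_l(n)$ count the primes of $\mathcal R_l$ that divide $n$, and put
$$\beta_l(n)=\sum_{r=0}^{2l}(-1)^r\binom{\kappa_l(n)}{r}.$$
We have $\beta_l\leq2^{\kappa_l}$ and $0\leq\beta_l-\mathbf 1_{\kappa_l=0}\leq\binom{\kappa_l}{2l+1}$. So the mean of $\beta_l$ over a period is
$$\bar\beta_l=\Big(1+O\Big(\frac1{(2l+1)!}\Big)\Big)\prod_{p\in\mathcal R_l}\Big(1-\frac1p\Big)\asymp1.$$
For $i\geq1$, set
$$\nu_i(\omega)=\prod_{l\geq i}\frac{\beta_l(L(\omega))}{\bar\beta_l}.$$

\begin{lemma}\label{majorant}
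Let $y$ be large in terms of $w$.

(a) $\E_\omega f(\omega)\geq1$.

(b) $f\leq c_02^i\nu_i$ for an absolute constant $c_0$, and $\nu_i\ll_i\nu_{i+1}$.

(c) Suppose that $8J(i+1)\leq2^i$. For distinct $e_1,\dots,e_J\in\Gamma$,
$$\E_t\prod_{a=1}^J\nu_i(e_a,t)=1+O_{w,J}\Big(\frac1{\log y}\Big),\qquad \E_t\,\nu_i(e_1,t)^J\leq y^{O_J(1)}.$$
\end{lemma}

\begin{proof}
Let $b\leq y$ be composed of primes dividing $Y$. By (\ref{PNT}), $L_e(t)/b$ is prime for $(1+o(1))M_ex/(b\varphi(M_e)\log x)$ values of $t$. Summing over $b$ and using Mertens' theorem gives $\E f\geq2e^\gamma+o(1)$, which proves (a).

If $f(\omega)\neq0$, then every $\kappa_l(L(\omega))$ is zero. Also $\prod_{l\geq i}\bar\beta_l\ll2^i\log y/\log x$. This gives the first part of (b). The second holds because $\kappa_i(L(\omega))\leq2^{i+2}$.

For (c), note that $\prod_{l\geq i}\beta_l(n)$ is a signed sum of conditions $d\mid n$ with $d\leq x^{4(i+1)2^{-i}}$. Each such $d$ is coprime to every $M_e$. We may therefore replace the average of $\prod_{a,l}\beta_l(L_{e_a}(t))$ by its mean over a period, with an error $O(x^{-1/2})$. This mean factors over $l$, and each factor is at most
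\begin{equation}\label{block}
\prod_{p\in\mathcal R_l}\Big(1+\frac{J2^J}p\Big)\ll_J1.
\end{equation}
This does not need the $e_a$ to be distinct, so it gives the second estimate.

For the first, let $\Delta=\prod_{a<a'}(M_{e_a}b_{e_{a'}}-M_{e_{a'}}b_{e_a})\neq0$. Put $\eta_p=1/p$ if $p\mid\Delta$, and $\eta_p=1/p^2$ otherwise. For $p>y^2$, the $J$ events $p\mid L_{e_a}(t)$ each have probability $1/p$, and they are disjoint unless $p\mid\Delta$. So their joint law is within $O_J(\eta_p)$, in total variation, of the law of $J$ independent events.

Pass to independent events one prime at a time. By the bound (\ref{block}) for the remaining primes, each step changes the $l$th factor by $O_J(\eta_p)$. That factor is therefore $\bar\beta_l^{\,J}\big(1+O_J(\sum_{p\in\mathcal R_l}\eta_p)\big)$. Finally, $\log|\Delta|\ll_{w,J}y^2$, so $\sum_{p>y^2}\eta_p\ll_{w,J}1/\log y$.
\end{proof}

For each $w$ we now fix $y=y(w)$, large enough that the errors in Lemma \ref{lines}(c) and in Lemma \ref{majorant}(c) for $J\leq w$ are at most $1/w$, and that
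\begin{equation}\label{large}
x/y>n_0(w+1)+\max\HH.
\end{equation}
Everything defined so far is now a sequence indexed by $w$. Limits in $w$ are taken along a fixed nonprincipal ultrafilter.

\section{The Cauchy-Schwarz Argument}\label{CS}

Let $S$ be a set of words $\alpha=(\alpha_1,\dots,\alpha_r)\in(\Z/B\Z)^r$, and let $F_\alpha$ be real functions on $\Omega$. Consider
$$\Theta=\E_{\omega\in\Omega}\ \E_{u_1,\dots,u_r\in\UU}\prod_{\alpha\in S}F_\alpha\big(\omega+\gamma_{\alpha_1}(u_1)+\dots+\gamma_{\alpha_r}(u_r)\big).$$
The proof of the next lemma resembles Bergelson's PET induction \cite{Be}, but it needs no additive structure on $\UU$.

\begin{lemma}\label{cauchy}
Let $r,|S|\leq K$, and let $\nu=\nu_i$ with $i$ large in terms of $K$. The following hold as $w\to\infty$, uniformly in $S$ and the $F_\alpha$.

(a) If every $F_\alpha$ equals $\nu+1$, then $\Theta=2^{|S|}+o(1)$.

(b) If $F_{\alpha^*}=\nu-1$ for one word $\alpha^*$, and $|F_\alpha|\leq\nu+1$ for the others, then $\Theta=o(1)$.
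\end{lemma}

\begin{proof}
Call a word \emph{known} if $F_\alpha=\nu\pm1$, and suppose first that all words are known. By Lemma \ref{lines}(a), two distinct words give the same point for a proportion at most $y^{1-w}$ of $(u_1,\dots,u_r)$. By H\"older's inequality and Lemma \ref{majorant}(c), these tuples contribute $O_K(y^{O_K(1)-w})$. For the other tuples we expand the product and apply Lemma \ref{majorant}(c). This proves (a), and it proves (b) when all words are known.

For the general case, we keep sets $Z_1,\dots,Z_r\subseteq\Z/B\Z$ with two properties: $\alpha_k^*\notin Z_k$ for every $k$, and every unknown word has $\alpha_k\in Z_k$ for some $k$. At the start we take $Z_k=\{\alpha_k:\alpha\in S\}\setminus\{\alpha_k^*\}$. We induct on
$$\sum_k\big(2^{|Z_k|}-1\big).$$
If this is zero, then all words are known. Otherwise choose $k$ and $\tau\in Z_k$.

Substitute $\omega-\gamma_\tau(u_k)$ for $\omega$. The factors with $\alpha_k=\tau$ no longer depend on $u_k$. Let $W$ be the product obtained by replacing each of them with $\nu+1$, and let $P$ be the product of the remaining factors. By Cauchy-Schwarz,
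$$\Theta^2\leq\E W\cdot\E\big[W\,(\E_{u_k}P)^2\big],$$
and $\E W\ll_K1$ by (a). Expand the square with variables $u_k',u_k''$, and substitute $\omega+\gamma_\tau(u_k')+\gamma_\tau(u_k'')$ for $\omega$.

We obtain an average of the same kind, in which the $k$th letter of each word has become two letters. A word with $\alpha_k=\tau$ becomes a known word with letters $(\tau,\tau)$. Any other word becomes two words, with letters $(\alpha_k,\tau)$ and $(\tau,\alpha_k)$, and both carry $F_\alpha$. The new words are distinct.

Take the copy with letters $(\alpha_k^*,\tau)$ as the new $\alpha^*$, and assign $Z_k\setminus\{\tau\}$ to both new positions. The two properties persist, and the displayed sum drops by 1. There are at most $K2^K$ steps, and each at most doubles the number of words. So a value of $i$ depending only on $K$ serves throughout.
\end{proof}

\section{Bounded Models}\label{models}

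Let $\VV$ be the algebra of real functions on $\Omega$ that are bounded uniformly in $w$. Let $\FF_i$ be the space of real functions with $|F|\ll\nu_i+1$ uniformly in $w$. By Lemma \ref{majorant}(b) we have $\VV\subseteq\FF_1\subseteq\FF_2\subseteq\cdots$, and we put $\FF=\bigcup_i\FF_i$.

For $h\in\Z$, define a function on $\Omega\times\UU\times\Z/B\Z$ by
$$F^{(h)}(\omega,u,j)=F(\omega+\gamma_{j+h}(u)).$$
Let $\mathcal A$ be the algebra generated by the $\phi^{(h)}$ with $\phi\in\VV$. The map $j\mapsto j+1$ induces an automorphism $T$ of $\mathcal A$, which preserves the positive functional $\lim_w\E$.

By the Gelfand and Riesz representation theorems, we may regard $\mathcal A$ as a dense subalgebra of $L^2(\mu)$ for an invertible measure-preserving system $(X,\mu,T)$, with $\int=\lim_w\E$. We identify $\phi$ with $\phi^{(0)}$, so that $\phi^{(h)}=T^h\phi$, and we write $\overline\VV$ for the closure of $\VV$ in $L^2(\mu)$. The space need not be separable, but each use of Theorem \ref{HK} involves finitely many functions and so takes place in a separable factor.

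A \emph{monomial of order $K$} is a product $\Phi=\prod_{h\in H}F_h^{(h)}$, where $H\subset\Z\setminus\{0\}$ is independent of $w$ and $|H|\leq K$. We call it \emph{bounded} if every $F_h$ lies in $\VV$. Put
$$D_\Phi(\omega)=\E_{u,j}\,\Phi(\omega-\gamma_j(u),u,j),$$
so that $\E F^{(0)}\Phi=\E_\omega FD_\Phi$.

\begin{lemma}\label{L2model}
Let $i$ be large in terms of $K$, and let $\Phi$ range over the monomials of order $K$ with factors in $\FF_i$.

(a) If $|F_h|\leq A_h(\nu_i+1)$, then up to an error $o(1)$ in mean square, $D_\Phi$ is an element of $\VV$ bounded by $\prod_h2A_h$.

(b) For each $F\in\FF_i$ there is an $\widetilde F\in\overline\VV$ such that, for all these $\Phi$,
$$\lim_w\E F^{(0)}\Phi=\int\widetilde FD_\Phi\,d\mu.$$
\end{lemma}

\begin{proof}
Write $\nu=\nu_i$. Expand $\E_\omega F_0D_\Phi D_{\Phi'}$ with variables $u,j,u',j'$, fix $j$ and $j'$, and substitute $\omega+\gamma_j(u)+\gamma_{j'}(u')$ for $\omega$. For large $w$ this gives an average $\Theta$ with the distinct words $(j,j')$, $(j+h,j')$ and $(j,j'+h')$.

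If every $F_h$ is $\nu+1$, then Lemma \ref{cauchy}(a), with the first word omitted, shows that $D_\Phi$ has mean $2^{|H|}+o(1)$ and mean square $4^{|H|}+o(1)$. So $D_\Phi$ tends to $2^{|H|}$ in mean square, and (a) follows by domination.

Taking $F_0=\nu-1$ in Lemma \ref{cauchy}(b) gives $\E(\nu-1)D^2=o(1)$ for every fixed linear combination $D$ of the $D_\Phi$. Hence
$$|\E FD|^2\ll_{F,i}\E(\nu+1)\cdot\E(\nu+1)D^2=4\,\E D^2+o(1).$$
So $D\mapsto\lim_w\E FD$ is a well-defined bounded functional on a subspace of $\overline\VV$, and (b) follows.
\end{proof}

We call $\widetilde F$ a \emph{model of order $K$} for $F$. For bounded monomials of order $K$ it satisfies
\begin{equation}\label{test}
\lim_w\E F^{(0)}\Phi=\int\widetilde F\,\Phi\,d\mu,
\end{equation}
because $\int\phi D_\Phi=\int\phi\,\Phi$ for all $\phi\in\VV$. A model may be unbounded, it may change sign when $F\geq0$, and it depends on $K$. We remove all three defects by projecting it.

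Let $\ZZ_s$ be the $\sigma$-algebra generated by the dual functions of Theorem \ref{HK}(a). Then $\ZZ_s\subseteq\ZZ_{s+1}$. Since the convergence in that theorem holds along arbitrary boxes,
$$\DD(F_v)\,\DD(F_v')=\lim_{N\to\infty}\E_{\bn\in[N]^{s+1}}\DD\big(F_v\cdot T^{v\cdot\bn}F_v'\big).$$
So the closed linear span of the dual functions contains the algebra they generate, and therefore equals $L^2(\ZZ_s)$.

\begin{lemma}\label{reflect}
If $F_0\in\overline\VV$ is orthogonal to every bounded monomial of order $2^{s+1}$, then $\E[F_0|\ZZ_s]=0$.
\end{lemma}

\begin{proof}
We prove the following by induction on $0\leq k\leq s+1$. If the $F_v$ are bounded for $v\neq0$, and lie in $\VV$ whenever $v_1=\dots=v_k=0$, then $\int F_0\DD(F_v)=0$. The case $k=0$ follows from the hypothesis, and the case $k=s+1$ gives the lemma.

Let $k\geq1$. For $\bn$ with $n_k=0$, let $U_\bn$ and $U_\bn'$ be the products of the $T^{v\cdot\bn}F_v$ over the faces $v_k=0$ and $v_k=1$. With $\mathcal I$ the invariant $\sigma$-algebra, the mean ergodic theorem gives
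\begin{equation}\label{faces}
\int F_0\DD(F_v)=\lim\E_\bn\int\E[U_\bn|\mathcal I]\,\E[U_\bn'|\mathcal I]\,d\mu.
\end{equation}
Now replace the second face by a copy of the first, with some $\phi\in\VV$ in place of $F_0$. The new family satisfies the condition for $k-1$, so (\ref{faces}) vanishes for it. Letting $\phi\to F_0$ in $L^2$ gives $\lim\E_\bn\|\E[U_\bn|\mathcal I]\|_2^2=0$. By Cauchy-Schwarz, (\ref{faces}) vanishes for the original family too.
\end{proof}

For $F\in\FF$ define
$$\Pi_sF=\E[\widetilde F|\ZZ_s],$$
where $\widetilde F$ is any model of order at least $2^{s+1}$. By (\ref{test}) and Lemma \ref{reflect}, this is independent of the model and linear in $F$. We also have
$$\Pi_s1=1,\qquad\int\Pi_sF=\lim_w\E F,\qquad\E[\Pi_{s'}F|\ZZ_s]=\Pi_sF\quad(s'\geq s).$$

\begin{theorem}\label{positive}
If $F\in\FF$ is nonnegative, then so is $\Pi_sF$. For every $F\in\FF$, the function $\Pi_sF$ is bounded.
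\end{theorem}

\begin{proof}
Let $\mathcal B$ be the algebra generated by the dual functions of elements of $\mathcal A$. It is dense in $L^2(\ZZ_s)$. By the Weierstrass approximation theorem, the squares of its elements are dense among the nonnegative functions of $L^2(\ZZ_s)$.

Let $\Psi\in\mathcal B$. Replace each dual function in $\Psi$ by its defining average over $(N,2N]^{s+1}$. This gives uniformly bounded $\Psi_N\in\mathcal A$ with $\Psi_N\to\Psi$ in $L^2$. For large $N$, the function $\Psi_N^2$ is a linear combination of bounded monomials of some order $K\geq2^{s+1}$ that does not depend on $N$. Take a model $\widetilde F$ of order $K$. If $F\geq0$, then
$$\int\Psi^2\,\Pi_sF=\int\Psi^2\widetilde F=\lim_N\int\Psi_N^2\widetilde F=\lim_N\lim_w\E F^{(0)}\Psi_N^2\geq0.$$
This proves the first claim.

For $i$ large in terms of $s$, Lemmas \ref{cauchy}(b) and \ref{reflect} give $\Pi_s\nu_i=1$. Since $|F|\ll\nu_i+1$ for all large $i$, the second claim follows from the first.
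\end{proof}

The bound in this proof is far too weak for the main theorems. We improve it in Section \ref{end}.

\section{Removing a Prime Dilation}\label{dilation}

For a prime $p$, let $\chi_p\in\VV$ be the indicator of $p\mid L(\omega)$. If $w\geq p$, then $p$ divides $B$ and $Y$, so by Lemma \ref{lines}(b), $\chi_p^{(h)}$ is the indicator of $p\mid N(\omega,u)+j+h$.

Hence for almost every $z\in X$ there is a unique $\zeta_p(z)\in[p]$ with $\chi_p(T^{\zeta_p(z)}z)=1$, and $\zeta_p(Tz)\equiv\zeta_p(z)-1\pmod p$. By invariance of $\mu$ and the Chinese remainder theorem, the $\zeta_p$ are independent and uniformly distributed.

Write $\E^{\log}_{p\leq D}$ for the average over primes with weights $1/p$. The functions $p\chi_p-1$ are orthogonal and have squared norm $p-1$. So
\begin{equation}\label{TK}
\E^{\log}_{p\leq D}\,p\chi_p\to1\quad\text{in }L^2(\mu).
\end{equation}
The next lemma is the entropy decrement argument of \cite{Ta} and \cite{TT}. We include the proof in our setting.

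\begin{lemma}\label{entropy}
Let $\phi_1,\dots,\phi_r$ be functions on $X$ taking finitely many values, let $h_1,\dots,h_r$ be positive integers, and put $\Phi_p=\prod_aT^{ph_a}\phi_a$. Then
$$\sum_p\frac1p\Big|\int(p\chi_p-1)\Phi_p\,d\mu\Big|^2<\infty.$$
\end{lemma}

\begin{proof}
Let $\mathbf X_l$ be the collection of all $T^n\phi_a$ with $1\leq n\leq2^{l+1}(1+\max h_a)$, and let $\mathbf Y_l=(\zeta_p)_{p\leq2^l}$. Write $\mathrm H$ for entropy and $\mathrm I$ for mutual information. The $\sigma$-algebra generated by $\mathbf Y_{l+1}$ is $T$-invariant, and the $\zeta_p$ are independent. Subadditivity and the chain rule therefore give
$$\tfrac12\mathrm H(\mathbf X_{l+1}|\mathbf Y_{l+1})\leq\mathrm H(\mathbf X_l|\mathbf Y_{l+1})\leq\mathrm H(\mathbf X_l|\mathbf Y_l)-\sum_{2^l<p\leq2^{l+1}}\mathrm I(\mathbf X_l;\zeta_p).$$
Dividing by $2^l$ and telescoping, we find that
$$\sum_l\ \sum_{2^l<p\leq2^{l+1}}\frac{\mathrm I(\mathbf X_l;\zeta_p)}p<\infty.$$
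For $2^l<p\leq2^{l+1}$,
$$\int p\chi_p\Phi_p\,d\mu=\sum_{n=1}^p\int T^n(\chi_p\Phi_p)\,d\mu=\int\Phi_p(T^{\zeta_p(z)}z)\,d\mu(z).$$
The last integrand is a bounded function of $(\mathbf X_l,\zeta_p)$. If these two variables were independent, its mean would be $\int\Phi_p$. By Pinsker's inequality, the squared difference is $O(\mathrm I(\mathbf X_l;\zeta_p))$.
\end{proof}

\begin{theorem}\label{count}
Let $F_1,\dots,F_r\in\FF$, let $h_1,\dots,h_r$ be distinct positive integers, and let $s\geq r$. Put
$$I(d)=\int\prod_{a=1}^rT^{dh_a}\Pi_sF_a\,d\mu.$$
Then, as $D\to\infty$,
\begin{gather}
\E_{d\leq D}\Big(\lim_w\E\prod_aF_a^{(dh_a)}-I(d)\Big)\to0,\label{countd}\\
\E^{\log}_{p\leq D}\Big(\lim_w\E\,p\chi_p^{(0)}\prod_aF_a^{(ph_a)}-I(p)\Big)\to0.\label{countp}
\end{gather}
\end{theorem}

\begin{proof}
Take models $\widetilde F_a$ of order $2^{s+1}$, using one space $\FF_i$ that contains all the $F_a$. Let $\varepsilon>0$. Choose $\phi_1,\dots,\phi_r\in\VV$ in turn, each taking finitely many values, with
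$$\|\widetilde F_a-\phi_a\|_2\leq\varepsilon/A_a,\qquad A_a=\prod_{b<a}(1+\sup|\phi_b|).$$
Implied constants below do not depend on $\varepsilon$, $d$ or $p$.

For (\ref{countd}), replace $F_1,F_2,\dots$ by $\phi_1,\phi_2,\dots$ in this order. By Lemma \ref{L2model}, the $a$th step costs $\int(\widetilde F_a-\phi_a)D_\Phi$, where $\Phi$ is the product of the other factors, shifted by $-dh_a$. Since $|D_\Phi|\ll A_a$, this is $O(\varepsilon)$.

By Theorem \ref{HK}(b), on average over $d$ we may then replace each $\phi_a$ by $\E[\phi_a|\ZZ_s]$. Finally, replace these by $\Pi_sF_a$, starting with $a=r$ and working down. When we reach $a$, the product of the other factors is $O(A_a)$ by Theorem \ref{positive}. So this step also costs $O(\varepsilon)$.

For (\ref{countp}), the monomial in the $a$th step is $\Phi'=\chi_p^{(-ph_a)}\Phi$. Since $\chi_p^{(-ph_a)}=\chi_p^{(0)}$ for $w\geq p$, we have $D_{\Phi'}=\chi_pD_\Phi$. The step therefore costs
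$$\ll A_a\int|\widetilde F_a-\phi_a|\,p\chi_p\,d\mu,$$
and by (\ref{TK}) the average of this over $p$ is $O(\varepsilon)$ in the limit. Lemma \ref{entropy} then removes the weight $p\chi_p$. We finish as before, using Theorem \ref{HK}(b) for primes and partial summation.
\end{proof}

\section{The Vinogradov Argument}\label{vin}

Call a stationary random sequence $(F_n)_{n\in\Z}$ with values in $[-1,1]$ \emph{$J$-uncorrelated} if there is an $R$ such that
$$\E\,F_{n_1}\cdots F_{n_J}=0$$
whenever the $n_a$ are pairwise more than $R$ apart. Define
$$J(0)=2,\qquad J(s)=(s^2+s+2)\,J(\lfloor s/2\rfloor).$$
For $s\geq1$ and $\lambda=\log_2s$, we have
$$\log_2J(s)\leq1+\sum_{0\leq k\leq\lambda}(2+2\lambda-2k)\leq\lambda^2+3\lambda+\tfrac{13}4,$$
and so
\begin{equation}\label{Jbound}
s\leq J(s)\leq10\,s^{\log_2s+3}.
\end{equation}

\begin{theorem}\label{vino}
Let $(F_n)$ be $J(s)$-uncorrelated, let $G/\Lambda$ be a filtered nilmanifold of degree $s$, and let $\Psi$ be continuous on $G/\Lambda$. Then
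$$\lim_{N\to\infty}\E\sup_g\Big|\frac1N\sum_{n\leq N}F_n\Psi(g(n)\Lambda)\Big|=0,$$
where $g$ runs over the polynomial sequences.
\end{theorem}

Vinogradov's mean value theorem handles abelian $G$ with about $s^2$ points. To reach that case we halve the degree. Put
$$s'=\lfloor s/2\rfloor,\qquad A=G_{s'+1}.$$
Then $A$ is normal, and it is abelian because $2s'+2>s$. The quotient $G/A\Lambda$ is a filtered nilmanifold of degree $s'$. Let $\pi:G/\Lambda\to G/A\Lambda$ be the projection. As in \cite{GT2}, we will cut the integers into progressions on which an orbit is almost constant, but we do this only for the projected orbit.

\begin{lemma}\label{local}
For each $\varepsilon>0$ there is a $C_\varepsilon$ such that, for each $M>s$, the following holds with some $\eta>0$. If $g$ is a polynomial sequence and the points $\pi(g(n)\Lambda)$, $0\leq n<M$, form a set of diameter at most $\eta$, then
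$$\Big|\Psi(g(n)\Lambda)-\sum_\xi c_\xi e(P_\xi(n))\Big|\leq2\varepsilon\qquad(0\leq n<M)$$
for some real polynomials $P_\xi$ of degree at most $s$ and coefficients with $\sum|c_\xi|\leq C_\varepsilon$.
\end{lemma}

\begin{proof}
Suppose first that the points coincide. Choose $z$ in a fixed compact subset of $G$ with $z\Lambda=g(0)\Lambda$, and write $z^{-1}g(n)=\prod_ag_a^{\binom na}$ with $g_a\in G_a$. This sequence lies in the group $A\Lambda$ for $0\leq n\leq s$. By induction on $a$, so does each $g_a$.

For $a\leq s'$, choose $\lambda_a\in\Lambda$ with $g_a\in A\lambda_a$. Then $\lambda_a\in G_a$, because $A\subseteq G_a$. The sequence
$$b(n)=z^{-1}g(n)\Big(\prod_{a\leq s'}\lambda_a^{\binom na}\Big)^{-1}$$
is polynomial and takes values in the vector group $A$. So it is an ordinary polynomial of degree at most $s$, and $g(n)\Lambda=zb(n)\Lambda$.

The functions $b\mapsto\Psi(zb\Lambda)$ on the torus $A/(A\cap\Lambda)$ are equicontinuous. Their Fej\'er means of one fixed order therefore approximate them all to within $\varepsilon$. This gives the conclusion with error $\varepsilon$, and with $C_\varepsilon$ independent of $M$.

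In general, the set of all tuples $(g(n)\Lambda)_{0\leq n<M}$ is compact. So if $\eta$ is small enough, our tuple is as close as we wish to one whose projections coincide.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vino}]
We induct on $s$. If $s=0$, then $G$ is trivial, and $\E|N^{-1}\sum F_n|^2\leq(2R+1)/N$. Now let $s\geq1$, assume that $|\Psi|\leq1$, and put $2t=s^2+s+2$. Fix $\varepsilon>0$ and $M>s$.

For a progression $P=\{a+dn:0\leq n<M\}$ with $d\geq1$, let
$$\|F\|_P=\sup_{\alpha\in\R^s}\Big|\frac1M\sum_{0\leq n<M}F_{a+dn}\,e(\alpha_1n+\dots+\alpha_sn^s)\Big|.$$
Let $\mathcal N$ be the set of integer points $\bn\in[0,M)^{2t}$ that satisfy
$$n_1^k+\dots+n_t^k=n_{t+1}^k+\dots+n_{2t}^k\qquad(1\leq k\leq s).$$
The $t$th power of the exponential sum has at most $t^sM^{s(s+1)/2}=t^sM^{t-1}$ frequencies. Cauchy-Schwarz and Parseval's identity give
$$\|F\|_P^{2t}\leq t^sM^{-t-1}\sum_{\bn\in\mathcal N}\prod_{l=1}^{2t}F_{a+dn_l}.$$
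Let $\mathcal N'\subseteq\mathcal N$ consist of the solutions whose coordinates are pairwise more than $R$ apart. To count the others, choose two close coordinates in $O_{s,R}(M)$ ways. By orthogonality and Theorem \ref{VMVT}, the remaining $s(s+1)$ coordinates can be chosen in $O_s(M^{t-1/2})$ ways. Hence
\begin{equation}\label{moment}
\|F\|_P^{2t}\leq t^sM^{-t-1}\sum_{\bn\in\mathcal N'}\prod_{l=1}^{2t}F_{a+dn_l}+O_{s,R}(M^{-1/2}).
\end{equation}

Take $\eta$ from Lemma \ref{local}. Let $(\rho_c)_{c\in\mathcal C}$ be a finite continuous partition of unity on $G/A\Lambda$, with supports of diameter at most $\eta$. By Szemer\'edi's theorem, applied repeatedly, there is an integer $K$ with the following property. For every coloring $\mathbf c\in\mathcal C^K$ of $[K]$, some family $\mathcal S_{\mathbf c}$ of disjoint monochromatic $M$-term progressions covers all but $\varepsilon K$ points. Put
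$$\rho_{\mathbf c}(n)=\prod_{k=1}^K\rho_{c_k}\big(\pi(g(n+k)\Lambda)\big),$$
so that $\sum_{\mathbf c}\rho_{\mathbf c}(n)=1$.

If $\rho_{\mathbf c}(n)>0$, then Lemma \ref{local} applies on $n+P$ for every $P\in\mathcal S_{\mathbf c}$. Averaging over the windows $n+[K]$ gives
$$\Big|\frac1N\sum_{n\leq N}F_n\Psi(g(n)\Lambda)\Big|\leq3\varepsilon+O(K/N)+C_\varepsilon W,$$
where
$$W=\frac1N\sum_{n\leq N}\sum_{\mathbf c}\rho_{\mathbf c}(n)\,\frac MK\sum_{P\in\mathcal S_{\mathbf c}}\|F\|_{n+P}.$$
The weights in $W$ have total mass at most 1. By H\"older's inequality and (\ref{moment}),
$$W^{2t}\leq O_{s,R}(M^{-1/2})+t^s\sum_{\mathbf c}\sum_{P\in\mathcal S_{\mathbf c}}\sum_{\bn\in\mathcal N'}\Big|\frac1N\sum_{n\leq N}\rho_{\mathbf c}(n)\prod_{l=1}^{2t}F_{n+a+dn_l}\Big|,$$
where $a$ and $d$ are the first term and the difference of $P$.

The three outer sums run over finite sets that do not depend on $N$ or $g$. For each $P$ and $\bn$, the sequence $n\mapsto\prod_lF_{n+a+dn_l}$ is stationary. It is $J(s')$-uncorrelated, because $2tJ(s')=J(s)$. Also $\rho_{\mathbf c}(n)$ is a fixed continuous function on $(G/A\Lambda)^K$, which has degree $s'$, evaluated along a polynomial sequence.

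By induction, the expected supremum over $g$ of each term tends to 0. The upper limit in the theorem is therefore at most $3\varepsilon+O_{s,R}(C_\varepsilon M^{-1/(4t)})$. Let $M\to\infty$ and then $\varepsilon\to0$.
\end{proof}

\begin{corollary}\label{vanish}
Let $s\geq1$ and $J=J(s)$, and let $F$ be a bounded real function on $X$. Suppose that
$$\lim_{D\to\infty}\E_{d\leq D}\int T^{dn_1}F\cdots T^{dn_J}F\,d\mu=0$$
for all distinct positive integers $n_1,\dots,n_J$. Then $\E[F|\ZZ_s]=0$.
\end{corollary}

\begin{proof}
We may assume that $|F|\leq1$. Choose $z$ according to $\mu$ and $d$ uniformly in $[D]$. Let $(F_n)$ be a weak limit point, as $D\to\infty$, of the random sequences $(F(T^{dn}z))_{n\in\Z}$. It is stationary and $J$-uncorrelated.

A ball of Lipschitz functions is totally bounded in the uniform norm. So Theorems \ref{inverse} and \ref{vino} give $\E\|(F_n)\|_{U^{s+1}[N]}\to0$. It follows that
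\begin{equation}\label{inf}
\inf_{N,d}\int\big\|n\mapsto F(T^{dn}z)\big\|_{U^{s+1}[N]}\,d\mu(z)=0.
\end{equation}
Let $F_0=F$, and let $|F_v|\leq1$ for $v\neq0$. For any $a\in\Z$ and $\mathbf b\in\Z^{s+1}$, Theorem \ref{HK}(a) gives
$$\int F\,\DD(F_v)\,d\mu=\lim\E_\bn\int\prod_vT^{v\cdot\bn+d(a+v\cdot\mathbf b)}F_v\,d\mu.$$
Average over the $(a,\mathbf b)$ for which every $a+v\cdot\mathbf b$ lies in $[N]$, and apply the Gowers-Cauchy-Schwarz inequality at each point of $X$. The left side is then bounded by the integral in (\ref{inf}), so it is zero. Thus $F$ is orthogonal to every dual function.
\end{proof}

\section{Bounds for $H_m^*$}\label{end}

Let $J=J(m)$, and let $i$ be the least positive integer with $8J(i+1)\leq2^i$. Then $2^i\ll J\log J$. By Lemmas \ref{lines}(a) and \ref{majorant}(c),
$$\lim_w\E\prod_{a=1}^J(\nu_i-1)^{(dn_a)}=0$$
for all $d\geq1$ and all distinct $n_1,\dots,n_J$.

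By Theorem \ref{positive} and (\ref{countd}), the function $\Pi_J(\nu_i-1)$ satisfies the hypothesis of Corollary \ref{vanish} with $s=m$. Hence $\Pi_m\nu_i=1$. Put $A=c_02^i$. Lemma \ref{majorant} and Theorem \ref{positive} now give
$$0\leq\Pi_mf\leq A,\qquad\int\Pi_mf\,d\mu\geq1.$$
By (\ref{Jbound}) we have $mA\ll m^{\log_2m+5}$. We choose the constant $c$ in Main Theorem \ref{main2} so that $|\HH|\geq mA$.

For numbers $z_h\in[0,1]$,
$$\sum_{\substack{\HH'\subseteq\HH\\|\HH'|=m}}\ \prod_{h\in\HH'}z_h\geq\sum_{h\in\HH}z_h-(m-1).$$
Indeed, both sides are affine in each variable, and when $r$ of the $z_h$ are 1 and the rest are 0, the inequality reads $\binom rm\geq r-m+1$. Take $z_h=T^{ph}\Pi_mf/A$ and integrate. For every prime $p$ we get
$$\sum_{\HH'}\int\prod_{h\in\HH'}T^{ph}\Pi_mf\,d\mu\geq A^m.$$
By (\ref{countp}), there are a prime $p$ and distinct $h_1,\dots,h_m\in\HH$ with
\begin{equation}\label{found}
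\lim_w\E\,\chi_p^{(0)}\prod_{a=1}^mf^{(ph_a)}>0.
\end{equation}

Represent $j$ by an integer in $[0,B)$. Discard the triples $(e,u,j)$ for which $j+p\max\HH\geq B$, or for which $e$ is exceptional in Lemma \ref{lines}(c). These form a proportion $o(1)$ of all triples. For each triple, the average over $t$ in (\ref{found}) is $O_m(1)$, by Lemma \ref{majorant}. So the discarded triples contribute nothing to the limit.

Hence for arbitrarily large $w$, some remaining term of (\ref{found}) is nonzero. For this term, $p$ divides $N+j$, where $N=N(\omega,u)$. Put $n=(N+j)/p$. By Lemma \ref{lines}(c) and the definition of $f$,
$$p(n+h_a)=\big(u+(j+ph_a)Y\big)\,b_aq_a\qquad(1\leq a\leq m),$$
where $b_a\leq y$ and $q_a\geq x/y$ is prime. For large $w$ we have $q_a>p$. So $q_a$ divides $n+h_a$, and
$$\frac{n+h_a}{q_a}\leq y^{w+1}\leq\big(\log(n+h_a)\big)^{w+1}.$$
Thus every $n+h_a$ is a $(w+1)$-near prime. But (\ref{large}) gives $n>n_0(w+1)$, which contradicts (\ref{fail}). This proves Main Theorem \ref{main2}.

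Applying it with $m+1$ in place of $m$, and with $\HH$ a set of consecutive integers, gives
$$H_m^*\ll(m+1)^{\log_2(m+1)+5}\ll m^{\log_2m+5},$$
and Main Theorem \ref{main1} follows.

\begin{thebibliography}{BDG}

\bibitem[BI]{BI} R. C. Baker and A. J. Irving, Bounded intervals containing many primes, Math. Z. 286 (2017), 821--841.
\bibitem[Ba]{Ba} W. D. Banks, On the OpenAI proof that Landau-Siegel zeros do not exist, arXiv:2610.15483.
\bibitem[Be]{Be} V. Bergelson, Weakly mixing PET, Ergodic Theory Dynam. Systems 7 (1987), 337--349.
\bibitem[BDG]{BDG} J. Bourgain, C. Demeter and L. Guth, Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three, Ann. of Math. 184 (2016), 633--682.
\bibitem[CFZ]{CFZ} D. Conlon, J. Fox and Y. Zhao, A relative Szemer\'edi theorem, Geom. Funct. Anal. 25 (2015), 733--762.
\bibitem[Da]{Da} H. Davenport, Multiplicative Number Theory, 3rd ed., Springer, 2000.
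\bibitem[FoH]{FoH} K. Ford and H. Halberstam, The Brun-Hooley sieve, J. Number Theory 81 (2000), 335--350.
\bibitem[FH]{FH} N. Frantzikinakis and B. Host, The logarithmic Sarnak conjecture for ergodic weights, Ann. of Math. 187 (2018), 869--931.
\bibitem[FHK]{FHK} N. Frantzikinakis, B. Host and B. Kra, The polynomial multidimensional Szemer\'edi theorem along shifted primes, Israel J. Math. 194 (2013), 331--348.
\bibitem[GT1]{GT1} B. Green and T. Tao, The primes contain arbitrarily long arithmetic progressions, Ann. of Math. 167 (2008), 481--547.
\bibitem[GT2]{GT2} B. Green and T. Tao, Yet another proof of Szemer\'edi's theorem, in An Irregular Mind, Springer, 2010, 335--342.
\bibitem[GT3]{GT3} B. Green and T. Tao, The quantitative behaviour of polynomial orbits on nilmanifolds, Ann. of Math. 175 (2012), 465--540.
\bibitem[GTZ]{GTZ} B. Green, T. Tao and T. Ziegler, An inverse theorem for the Gowers $U^{s+1}[N]$-norm, Ann. of Math. 176 (2012), 1231--1372.
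\bibitem[HB1]{HB1} D. R. Heath-Brown, Prime twins and Siegel zeros, Proc. London Math. Soc. (3) 47 (1983), 193--224.
\bibitem[HB2]{HB2} D. R. Heath-Brown, The divisor function at consecutive integers, Mathematika 31 (1984), 141--149.
\bibitem[Hi]{Hi} A. Hildebrand, On a conjecture of Balog, Proc. Amer. Math. Soc. 95 (1985), 517--523.
\bibitem[HK]{HK} B. Host and B. Kra, Nonconventional ergodic averages and nilmanifolds, Ann. of Math. 161 (2005), 397--488.
\bibitem[Ke]{Ke} B. Kerr, A simpler proof that there are no Landau-Siegel zeros, arXiv:2610.21099.
\bibitem[Le]{Le} P. Lewulis, Clusters of primes revisited, arXiv:2610.41113.
\bibitem[Ma]{Ma} J. Maynard, Small gaps between primes, Ann. of Math. 181 (2015), 383--413.
\bibitem[OA]{OA} OpenAI, Uniform exclusion of Landau-Siegel zeros, preprint, October 2026, \url{https://github.com/openai/math}.
\bibitem[Po]{Po} D. H. J. Polymath, Variants of the Selberg sieve, and bounded intervals containing many primes, Res. Math. Sci. 1:12 (2014).
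\bibitem[St1]{St1} J. Stadlmann, On primes in arithmetic progressions and bounded gaps between many primes, arXiv:2309.00425.
\bibitem[St2]{St2} J. Stadlmann, Bounded gaps between primes, arXiv:2608.31126.
\bibitem[Sz]{Sz} E. Szemer\'edi, On sets of integers containing no $k$ elements in arithmetic progression, Acta Arith. 27 (1975), 199--245.
\bibitem[Ta]{Ta} T. Tao, The logarithmically averaged Chowla and Elliott conjectures for two-point correlations, Forum Math. Pi 4 (2016), e8.
\bibitem[TT]{TT} T. Tao and J. Ter\"av\"ainen, The structure of logarithmically averaged correlations of multiplicative functions, with applications to the Chowla and Elliott conjectures, Duke Math. J. 168 (2019), 1977--2027.
\bibitem[TZ]{TZ} T. Tao and T. Ziegler, Narrow progressions in the primes, arXiv:1409.1327.
\bibitem[Wr]{Wr} T. Wright, Prime tuples and Siegel zeros, arXiv:2111.14054.
\bibitem[Ya]{Ya} Z. Yang, Note on the largest prime factors of consecutive integers II, arXiv:2611.25495.
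\bibitem[Zh]{Zh} Y. Zhang, Bounded gaps between primes, Ann. of Math. 179 (2014), 1121--1174.

\end{thebibliography}

\end{document}
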